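# Hessian residue forms and inequalities interpolating between those of Petrovskii–Oleinik and Smith–Thom

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

### 1.1. The subject of the paper

Let $X$ be a non-singular real projective variety of dimension $m$, with complex point set $\mathbb CX$ and real part $\mathbb RX$. Two classical inequalities control the $\mathbb Z/2$-Betti numbers $b_q(\mathbb RX)$. The Smith–Thom inequality bounds their sum. The Petrovskii–Oleinik inequality bounds their alternating sum, and says nothing when $m$ is odd.

We show that, for hypersurfaces, these are the two ends of a chain of inequalities. Its intermediate members are new restrictions on the Betti numbers, in odd as well as in even dimensions. For example, Harnack's bound on the number of ovals of a plane curve is sharp. We find that its analogue for the number of components of a hypersurface is not asymptotically sharp in any odd dimension $m\ge3$, and that in high dimensions it is too large by a factor of at least $2-o(1)$.

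### 1.2. The Smith–Thom and Petrovskii–Oleinik inequalities

Writing $b_*$ for the total Betti number, the two inequalities read

$$b_*(\mathbb RX)\le b_*(\mathbb CX),\tag{1-1}$$

$$|\chi(\mathbb RX)-1|\le h^{m/2,m/2}(X)-1\qquad(m\text{ even}).\tag{1-2}$$

For surfaces, (1-2) goes back to Comessatti. For hypersurfaces, Petrovskii and Oleinik [P], [PO] derived it from the Euler–Jacobi formula. The formulation by Hodge numbers is due to Kharlamov [Kh]. Arnold [A] and Khovanskii [Kho] interpreted the Petrovskii–Oleinik bounds as estimates for the signature of a quadratic form. Finashin [F] extended the Petrovskii and Arnold inequalities to singular varieties of even dimension, using the intersection form of real cycles in $\mathbb CX$. For a non-singular variety of odd dimension, that form vanishes.

By Poincaré duality, (1-1) gives

$$2b_0(\mathbb RX)\le b_*(\mathbb CX).\tag{1-3}$$

For $m=1$ this is Harnack's bound. For even $m$ it is improved by (1-2). For odd $m$ it has remained, to our knowledge, the best asymptotic bound for hypersurfaces of large degree; see [B] and [Arn] for the known estimates and constructions. The Petrovskii–Oleinik bound for the Euler characteristic of one side of a hypersurface does not help here, since balls lying on opposite sides contribute with opposite signs.

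The bound (1-1) itself is asymptotically sharp [IV]. Stronger restrictions on individual Betti numbers are known for special classes of patchworked hypersurfaces [IS], [RS], [D].

### 1.3. The results

For $0\le k,q\le m$, define the Krawtchouk numbers $K_k(q)$ and their normalizations $\kappa_k(q)$ by

$$\sum_kK_k(q)u^k=(1+u)^{m-q}(1-u)^q,\qquad \kappa_k(q)=K_k(q)\Big/\binom mk .\tag{1-4}$$

Put

$$\chi_k(\mathbb RX)=\sum_q(-1)^q\kappa_k(q)\,b_q(\mathbb RX),\qquad \eta_k(X)=\sum_{|m-2i|\le k}h^{i,m-i}(X).$$

We have $\kappa_0=1$, $\kappa_1(q)=1-2q/m$ and $\kappa_m(q)=(-1)^q$. Thus $\chi_0$ is the Euler characteristic, and $\chi_m$ is the total Betti number. By Poincaré duality, $\chi_k=0$ unless $k\equiv m \pmod 2$.

**1.3.1. Theorem.** *Let $V$ be a non-singular real projective variety of dimension $m+1\ge2$, and let $L$ be a very ample real line bundle on $V$. Let $X\subset V$ be a non-singular hypersurface defined by a real section of $L^d$. If $0\le k\le m$ and $k\equiv m\pmod 2$, then*

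$$|\chi_k(\mathbb RX)|\le\eta_k(X)+\frac km\bigl(b_*(\mathbb CX)-b_*(\mathbb RX)\bigr)+O(d^m),\tag{1-5}$$

*where the implied constant depends only on $V$ and $L$.*

Both $\eta_k(X)$ and $b_*(\mathbb CX)$ have order $d^{m+1}$. Up to the error term, the case $k=0$ is (1-2), and the case $k=m$ is (1-1). For $V=\mathbb P^{m+1}$ we also obtain an explicit inequality in every degree, Theorem 3.3.1.

**1.3.2. Corollary.** *If, in addition, $m\ge3$ is odd, then*

$$2b_0(\mathbb RX)\le b_*(\mathbb CX)-\frac m{m-1}\sum_{i\le(m-3)/2}h^{i,m-i}(X)+O(d^m).$$

*In particular, a non-singular threefold of degree $d$ in $\mathbb RP^4$ has at most $\frac{15}{32}d^4+O(d^3)$ connected components.*

The next results are uniform in the degree. Let $P_X(t)=\sum_q b_q(\mathbb RX)t^q$. The Petrovskii–Oleinik inequality says that $P_X$ is small at the single point $t=-1$. We show that it is small on an interval.

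**1.3.3. Theorem.** *Let $X\subset\mathbb P^{m+1}$, $m\ge1$, be a non-singular real hypersurface of any degree $d\ge3$. Then, for $0\le s\le1$,*

$$|P_X(-s)|\le 12\,\frac{4+m(1-s)}{\sqrt{m+1}}\;b_*(\mathbb CX).$$

**1.3.4. Corollary.** *For $X$ as in Theorem 1.3.3 the following holds. Here $o(1)$ tends to $0$ as $m\to\infty$, uniformly in $d$ and $X$.*

1. $b_0(\mathbb RX)\le\bigl(\frac14+\frac{48}{\sqrt{m+1}}\bigr)\,b_*(\mathbb CX)$.
2. *For every fixed continuous function $\varphi$ on $[0,1]$,*
$$\sum_q(-1)^q\varphi(q/m)\,b_q(\mathbb RX)=o(1)\,b_*(\mathbb CX).$$
3. *For every fixed $\theta<\frac12$, the sum of $b_q(\mathbb RX)$ over even $q\le\theta m$ is at most $(\frac14+o(1))\,b_*(\mathbb CX)$. The same is true for odd $q\le\theta m$.*

Part (2) says that the even and the odd homology of $\mathbb RX$ must balance in every range of degrees proportional to $m$, and not merely in total.

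Finally, the constant $\frac14$ persists for hypersurfaces with arbitrary singularities.

**1.3.5. Theorem.** *Let $f$ be a real polynomial of degree at most $d$ in $n\ge2$ variables. Then each of the sets $\{f=0\}$ and $\{f\ne0\}$ in $\mathbb R^n$ has at most*

$$\Bigl(\frac14+\frac8{\sqrt n}\Bigr)d^n+O_n(d^{n-1})$$

*connected components.*

The proofs start, as in [PO] and [Kho], from the residue form on the critical points of a Morse function. That form sees only the determinant of the Hessian, and hence only the parity of the Morse index. The new step is to twist it by the $k$-th exterior power of the Hessian. The signature of the twisted form depends on the index itself. Since the entries of the Hessian have low degree, the Euler–Jacobi formula still supplies a large isotropic subspace.

### 1.4. Conventions

Betti numbers are taken with coefficients in $\mathbb Z/2$, and $\mathbb CV$ is assumed connected. We put $n=m+1$, except in §2 and §6, where $n$ is just the number of variables. The signature of a real symmetric matrix $G$ is denoted by $\sigma(G)$. The matrix of its $k\times k$ minors is denoted by $\Lambda^kG$. For $a\in\mathbb Z^n$ we put $|a|=\sum a_i$.

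A small real perturbation of a non-singular hypersurface does not change the topology of its real part. We may therefore assume that its equation satisfies any non-empty Zariski open condition.

## §2. Residue forms with matrix coefficients

### 2.1. A signature estimate

Let $\Sigma$ be a set of $\mu$ points with an involution $x\mapsto\bar x$, and let $\mathbb R\Sigma$ be its fixed point set. Denote by $A$ the real algebra of functions $u:\Sigma\to\mathbb C$ with $u(\bar x)=\overline{u(x)}$. It has dimension $\mu$.

**2.1.1. Lemma.** *Let $w\in A$ be nowhere zero, and let $G$ be a symmetric $r\times r$ matrix over $A$ which is non-degenerate at every point of $\Sigma$. Let $U\subset A$ be a subspace such that $\sum_{x\in\Sigma}(wG_{ij}uu')(x)=0$ for all $i,j$ and all $u,u'\in U$. Then*

$$\Bigl|\sum_{x\in\mathbb R\Sigma}\operatorname{sign}w(x)\,\sigma(G(x))\Bigr|\le r(\mu-2\dim U).$$

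*Proof.* Consider the real symmetric form $\sum_x w(x)\,v(x)^TG(x)v'(x)$ on $A^r$. It is non-degenerate, and splits orthogonally according to the orbits of the involution.

A real point contributes $\operatorname{sign}w(x)\,\sigma(G(x))$ to the signature. A conjugate pair contributes the signature of the real part of a complex quadratic form. This is zero, because multiplication by $\sqrt{-1}$ reverses the sign of such a form.

The subspace $U^r$ is isotropic, so both inertia indices are at least $r\dim U$. Their sum is $r\mu$. ∎

### 2.2. Polynomial systems

Let $f_1,\dots,f_n\in\mathbb R[x_1,\dots,x_n]$ have degrees $d_1,\dots,d_n$. Call this system *non-degenerate* if the leading forms have no common zero in $\mathbb C^n\setminus 0$, and the Jacobian determinant $J$ does not vanish on the set $\Sigma\subset\mathbb C^n$ of common zeros. Then $\Sigma$ has $\mu=\prod d_i$ points. Put $\nu=\sum(d_i-1)$ and

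$$\Pi(\delta)=\#\bigl\{a\in\mathbb Z^n:\ 0\le a_i<d_i,\ \ \bigl|\,2|a|-\nu\,\bigr|\le\delta\bigr\}.$$

**2.2.1. Proposition.** *Suppose that the system is non-degenerate. Let $G$ be a symmetric $r\times r$ matrix of real polynomials of degree at most $\delta$, with $\det G\ne0$ on $\Sigma$. Then*

$$\Bigl|\sum_{x\in\mathbb R\Sigma}\operatorname{sign}J(x)\,\sigma(G(x))\Bigr|\le r\,\Pi(\delta).$$

For $r=1$ this is the estimate of Petrovskii–Oleinik and Khovanskii [Kho], and the proof is the same.

*Proof.* The Euler–Jacobi formula states that $\sum_{x\in\Sigma}g(x)/J(x)=0$ whenever $\deg g<\nu$. So Lemma 2.1.1 applies with $w=1/J$, if $U$ consists of the restrictions of polynomials of degree less than $(\nu-\delta)/2$.

Filter $A=\mathbb R[x]/(f_1,\dots,f_n)$ by degree. The associated graded algebra is the quotient of $\mathbb R[x]$ by the leading forms, which make a regular sequence. Its Hilbert series is $\prod_i(1+t+\dots+t^{d_i-1})$. Hence $\dim U$ is the number of $a$ with $0\le a_i<d_i$ and $2|a|<\nu-\delta$. The symmetry $a_i\mapsto d_i-1-a_i$ gives $\mu-2\dim U=\Pi(\delta)$. ∎

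### 2.3. Exterior powers

**2.3.1. Lemma.**

1. *If $h$ is a non-degenerate real symmetric $m\times m$ matrix with $q$ negative eigenvalues, then $\sigma(\Lambda^kh)=K_k(q)$. In particular, $|\kappa_k(q)|\le1$.*
2. *For $0\le q<m$, we have $|\kappa_k(q)-\kappa_k(q+1)|\le2k/m$.*
3. *If $p=(1-s)/2$, then $s^q=\sum_k\binom mkp^k(1-p)^{m-k}\kappa_k(q)$.*

*Proof.* Congruent matrices have congruent exterior powers. So in (1) we may take $h=\operatorname{diag}(\epsilon_1,\dots,\epsilon_m)$ with $\epsilon_i=\pm1$. Then $\sum_k\sigma(\Lambda^kh)u^k=\prod_i(1+\epsilon_iu)$.

The differences $K_k(q)-K_k(q+1)$ have generating function $2u(1+u)^{m-1-q}(1-u)^q$. They are therefore bounded in absolute value by $2\binom{m-1}{k-1}=\frac{2k}m\binom mk$, which proves (2).

For (3), substitute $u=p/(1-p)$ in (1-4) and multiply by $(1-p)^m$. ∎

## §3. The inequalities for hypersurfaces in projective space

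### 3.1. The Hessian at the critical points of a pencil

Let $f(x_0,y_1,\dots,y_m)=0$ be a real equation of $X$ in real local coordinates. Write $f_0=\partial f/\partial x_0$ and $f_i=\partial f/\partial y_i$. Let $H=(\partial^2f/\partial y_i\partial y_j)$, an $m\times m$ matrix.

The critical points of $x_0|_X$ are the solutions of

$$f=f_1=\dots=f_m=0.\tag{3-1}$$

At such a point, the Jacobian of (3-1) and the Hessian of $x_0|_X$ in the coordinates $y$ are

$$J=f_0\det H,\qquad h=-H/f_0 .$$

Put $\epsilon=1$ if $k\equiv m\pmod 2$, and $\epsilon=0$ otherwise. Define

$$G_k=f_0^{\,\epsilon}\,\Lambda^kH .$$

This matrix is non-degenerate at every solution of (3-1) where $J\ne0$.

**3.1.1. Lemma.** *At a real non-degenerate critical point of index $q$,*

$$\operatorname{sign}J\cdot\sigma(G_k)=(-1)^{m+k}\,(-1)^qK_k(q).$$

*Proof.* Substituting $H=-f_0h$ gives $J\,G_k=(-1)^{m+k}f_0^{\,m+k+1+\epsilon}\det h\cdot\Lambda^kh$. The exponent of $f_0$ is even, and $\operatorname{sign}\det h=(-1)^q$. Now apply Lemma 2.3.1(1). ∎

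### 3.2. From Morse numbers to Betti numbers

In this subsection $X$ is any non-singular real projective variety of dimension $m\ge1$. Let $s_0,s_1$ be real sections of a line bundle on $X$, with the following properties.

- The subvarieties $Y=\{s_0=0\}$ and $Z=\{s_0=s_1=0\}$ are cut out transversally.
- The function $x_0=s_1/s_0$ has only non-degenerate critical points on $\mathbb CX\setminus\mathbb CY$.

Let $\mu$ be the number of these critical points, and let $c_q$ be the number of the real ones having index $q$. Put $M(t)=\sum c_qt^q$.

**3.2.1. Lemma.** *There is a polynomial $Q$ of degree less than $m$, with non-negative coefficients, such that*

$$P_X(t)=M(t)-tP_Z(t)+(1+t)\bigl(P_Y(t)-Q(t)\bigr).\tag{3-2}$$

*Moreover, $2Q(1)\le\mu+2b_*(\mathbb RY)-b_*(\mathbb RX)$.*

*Proof.* Let $N$ be the real blow-up of $\mathbb RX$ along $\mathbb RZ$. The projection $N\to\mathbb RX$ has degree $1$ mod $2$ on each component, so it is injective on cohomology. The exceptional set is a projective line bundle over $\mathbb RZ$. The usual blow-up formula follows: the Poincaré polynomial of $N$ is $P_X+tP_Z$.

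The pencil defines a Morse map $x_0:N\to\mathbb RP^1$. By transversality, it has no critical points on the exceptional set or on the fiber $\mathbb RY$ over $\infty$.

For large $R$, build $N$ in three steps. Start with a collar of the fiber $\{x_0=-R\}\cong\mathbb RY$. Attach one handle for each critical point, to obtain $\{|x_0|\le R\}$. Finally, attach $\mathbb RY\times[0,1]$ along both ends. The three steps contribute $P_Y$, $M$ and $tP_Y$, so the Morse inequalities give

$$P_Y+M+tP_Y=P_X+tP_Z+(1+t)Q,$$

where $Q$ has non-negative coefficients. This is (3-2). The last assertion follows by putting $t=1$. ∎

For a polynomial $C(t)=\sum_{q\le m}a_qt^q$, write $\chi_k(C)=\sum(-1)^q\kappa_k(q)a_q$. Thus $\chi_k(\mathbb RX)=\chi_k(P_X)$.

**3.2.2. Corollary.** *For $0\le k\le m$,*

$$|\chi_k(\mathbb RX)|\le|\chi_k(M)|+\frac km\bigl(\mu+4b_*(\mathbb CY)-b_*(\mathbb RX)\bigr)+b_*(\mathbb CZ).$$

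*Proof.* By Lemma 2.3.1, $|\chi_k(t^q)|\le1$, and $|\chi_k((1+t)t^q)|\le2k/m$ for $q<m$. Applying $\chi_k$ to (3-2), we get

$$|\chi_k(P_X)-\chi_k(M)|\le P_Z(1)+\tfrac{2k}m\bigl(P_Y(1)+Q(1)\bigr).$$

It remains to use the bound for $Q(1)$, together with (1-1) for $Y$ and $Z$. ∎

### 3.3. The explicit inequalities

A non-singular complex hypersurface of degree $d\ge2$ and dimension $m\ge0$ in projective space has total Betti number

$$B_m=\frac{(d-1)^{m+2}+(-1)^m(d-1)}d+m+1.\tag{3-3}$$

Put $B_{-1}=0$ and $\mu_m=d(d-1)^m$. For the degrees $(d,d-1,\dots,d-1)$ of the system (3-1), let

$$\Pi_k=\Pi(\delta_k),\qquad\delta_k=k(d-2)+\epsilon(d-1).$$

**3.3.1. Theorem.** *Let $X\subset\mathbb P^{m+1}$, $m\ge1$, be a non-singular real hypersurface of degree $d\ge2$. Then, for $0\le k\le m$,*

$$|\chi_k(\mathbb RX)|\le\Pi_k+\frac km\bigl(\mu_m+4B_{m-1}-b_*(\mathbb RX)\bigr)+B_{m-2}.$$

*Proof.* Let $(x_0,y_1,\dots,y_m)$ be affine coordinates, and let $f$ be the affine equation of $X$. Non-degeneracy of the system (3-1) is a Zariski open condition on $f$. It is non-empty, as is shown by $f=x_0^d+\sum(y_i^d+y_i)+c$ with generic $c$.

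So we may assume that (3-1) is non-degenerate, and that the pencil $x_0=\mathrm{const}$ satisfies the assumptions of 3.2. Then $\mu=\mu_m$, while $Y$ and $Z$ are non-singular hypersurfaces of degree $d$.

The matrix $G_k$ has size $\binom mk$, and its entries have degree at most $\delta_k$. By Proposition 2.2.1 and Lemma 3.1.1,

$$|\chi_k(M)|\le\Pi_k\qquad\text{for all }0\le k\le m.\tag{3-4}$$

Now apply Corollary 3.2.2. ∎

### 3.4. Comparison with the Hodge numbers

Put

$$\Theta(x)=\operatorname{vol}\Bigl\{u\in[0,1]^n:\sum u_i\le x\Bigr\}=\frac1{n!}\sum_j(-1)^j\binom nj(x-j)_+^n .$$

Note that $\Theta(n-x)=1-\Theta(x)$.

By Griffiths [G], for a hypersurface in $\mathbb P^n$ the primitive part of $h^{m-i,i}$ is the number of integer points $a\in[1,d-1]^n$ with $id<|a|<(i+1)d$. This gives the case $V=\mathbb P^n$, $L=\mathcal O(1)$ of the formula

$$h^{m-i,i}(X)=v\,d^n\bigl(\Theta(i+1)-\Theta(i)\bigr)+O(d^m),\qquad v=c_1(L)^n.\tag{3-5}$$

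The same formula holds for all $V$ and $L$. Indeed, by the Lefschetz hyperplane theorem, the Hodge numbers of $X$ outside the middle dimension do not depend on $d$. By the Hirzebruch–Riemann–Roch formula, $\chi(X,\Omega_X^i)$ is a polynomial in $d$ of degree at most $n$. Its coefficient of $d^n$ is a universal multiple of $v$, and this multiple is determined by the case of $\mathbb P^n$.

The Lefschetz theorem with $\mathbb Z/2$-coefficients also shows that $b_*(\mathbb CX)=\sum_i h^{m-i,i}(X)+O(1)$. Consequently, for $k\equiv m\pmod2$,

$$b_*(\mathbb CX)=v\,d^n+O(d^m),\qquad\eta_k(X)=v\,d^n\Bigl(1-2\Theta\bigl(\tfrac{m-k}2\bigr)\Bigr)+O(d^m).\tag{3-6}$$

In projective space, for such $k$, we have $\delta_k=(k+1)d+O(1)$ and $\nu=nd+O(1)$. Hence $\Pi_k=\eta_k(X)+O(d^m)$, and Theorem 3.3.1 implies (1-5).

## §4. The inequalities in an arbitrary ambient variety

### 4.1. The critical set as the zero set of a section

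Fix real sections $s_0,s_1$ of $L$ which span a Lefschetz pencil on $V$, with $D=\{s_0=0\}$ non-singular. Put $x_0=s_1/s_0$. Let $V^\circ$ be the complement of the base locus and of the finitely many critical points of the pencil.

The tangent spaces to the members of the pencil define a section over $V^\circ$ of the Grassmann bundle of hyperplanes in $TV$. Let $W$ be a real resolution of the closure of this section, chosen so that $W\to V$ is an isomorphism over $V^\circ$. Let $T$ be the tautological bundle of rank $m$ on $W$. We keep the notation $L$ for the pull-back of $L$ to $W$; it is nef.

Let $E$ be the quotient of the pulled-back bundle of $1$-jets of $L^d$ obtained by restricting differentials to $T$. It has rank $n$, and fits into an exact sequence

$$0\to T^*\otimes L^d\to E\to L^d\to0.\tag{4-1}$$

Every $F\in H^0(V,L^d)$ defines a section $j(F)$ of $E$. These sections generate $E$, because $L^d$ is very ample.

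By Bertini's theorem, for generic $F$ the section $j(F)$ vanishes transversally, and its zero set $\Sigma$ avoids any prescribed proper subvariety of $W$. We may also assume that $X=\{F=0\}$ is transversal to $D$ and to the base locus, and avoids the critical points of the pencil on $V$. Then the assumptions of 3.2 hold, $\Sigma$ is the critical set of $x_0$ on $\mathbb CX\setminus \mathbb CD$, and

$$\mu=c_n(E)=v\,d^n+O(d^m).\tag{4-2}$$

Let $R_a$ be the space of real regular functions on $V\setminus D$ having a pole of order at most $a$ along $D$. Thus $R_a=s_0^{-a}H^0(V,L^a)$, where only real sections are taken. Let $U_a$ be the space of restrictions of these functions to $\Sigma$.

**4.1.1. Lemma.** *If $a=O(d)$, then $\dim U_a=v\,d^n\,\Theta(a/d)+O(d^m)$.*

*Proof.* For a fixed vector bundle $\mathcal F$ on $W$ and for $b=O(d)$, we have

$$h^0(\mathcal F\otimes L^b)=\operatorname{rk}\mathcal F\cdot\frac{v\,b_+^n}{n!}+O(d^m),\qquad h^i(\mathcal F\otimes L^b)=O(d^m)\quad(0<i<n).\tag{4-3}$$

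For $b\ge0$, this follows from Riemann–Roch and the estimate $h^i(\mathcal F\otimes L^b)=O((1+b)^{n-i})$, valid for nef $L$ [La, Theorem 1.4.40]. For $b<0$, it follows from the same estimate by Serre duality.

Consider the Koszul resolution of $\mathcal O_\Sigma\otimes L^a$, with terms $C_j=\Lambda^jE^*\otimes L^a$ for $0\le j\le n$. By (4-1), $C_j$ is an extension of two fixed bundles, of total rank $\binom nj$, each twisted by $L^{a-jd}$. So the estimates (4-3) hold for $C_j$, with $b=a-jd$.

For $1\le j\le n$, let $I_j$ be the image of $C_j$ in $C_{j-1}$. Then $I_n=C_n$, and there are exact sequences

$$0\to I_{j+1}\to C_j\to I_j\to0 .$$

Descending induction on $j$ gives $h^i(I_j)=O(d^m)$ for $1\le i\le j-1$. Therefore $h^0(I_j)=h^0(C_j)-h^0(I_{j+1})+O(d^m)$ for $1\le j<n$.

The sections of $I_1$ are the sections of $L^a$ vanishing on $\Sigma$, and $H^0(W,L^a)=H^0(V,L^a)$. Hence

$$\dim U_a=h^0(C_0)-h^0(I_1)=\sum_j(-1)^j\binom nj\frac{v\,(a-jd)_+^n}{n!}+O(d^m).\qquad∎$$

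### 4.2. The Euler–Jacobi relation

Choose real regular functions $y_1,\dots,y_m$ on $V\setminus D$ such that $dx_0\wedge dy_1\wedge\dots\wedge dy_m\not\equiv0$. They define a rational section

$$\tau=(dx_0\wedge dy_1\wedge\dots\wedge dy_m)\otimes(dy_1\wedge\dots\wedge dy_m)|_T$$

of $K_W\otimes\det T^*$. By clearing denominators, choose a non-zero real regular function $\rho$ on $V\setminus D$ and an integer $c\ge0$, both independent of $d$, with the following properties.

- **(a)** The functions $x_0,y_1,\dots,y_m$ are local coordinates wherever $\rho\ne0$.
- **(b)** The operators $\rho^2\,\partial/\partial x_0$ and $\rho^2\,\partial^2/\partial y_i\partial y_j$ map $R_d$ into $R_{d+c}$ for every $d\ge0$.
- **(c)** The section $s_0^c\rho^2\tau$ is regular on $W$.

For (b), note that a fixed differential operator which is regular on $V\setminus D$ raises the pole order along $D$ by a bounded amount.

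We assume that $\Sigma$ avoids $D$ and $\{\rho=0\}$. Put $f=F/s_0^d$. Then the notation of 3.1 applies at every point of $\Sigma$.

We use the residue theorem in the following form [GH]. If a section $\xi$ of a bundle $E$ of rank $n$ on a compact complex $n$-manifold vanishes transversally, then $\sum_{\xi(x)=0}\omega(x)/\det d\xi(x)=0$ for every $\omega\in H^0(K\otimes\det E)$.

Here $\det E=\det T^*\otimes L^{nd}$. Near $\Sigma$ the section $j(F)$ has components $(f,f_1,\dots,f_m)$, so $\det dj(F)=J\,\tau\,s_0^{nd}$ on $\Sigma$. Taking $\omega=g\rho^2\tau s_0^{nd}$ and using (c), we obtain

$$\sum_{x\in\Sigma}\frac{\rho(x)^2g(x)}{J(x)}=0\qquad\text{for all }g\in R_{nd-c}.\tag{4-4}$$

### 4.3. Proof of Theorem 1.3.1

Let $k\equiv m\pmod2$. We apply Lemma 2.1.1 to

$$w=\rho^2/J,\qquad G=\rho^{2k+2}G_k,\qquad U=U_a,\qquad a=\Bigl\lfloor\tfrac12\bigl((m-k)d-(k+2)c\bigr)\Bigr\rfloor .$$

By (b), the entries of $G$ lie in $R_{(k+1)(d+c)}$. Since $2a+(k+1)(d+c)\le nd-c$, the relation (4-4) verifies the hypothesis of the lemma. Even powers of $\rho$ do not affect signs at real points. So Lemmas 3.1.1 and 4.1.1, together with (4-2) and (3-6), give

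$$|\chi_k(M)|\le\mu-2\dim U_a=v\,d^n\Bigl(1-2\Theta\bigl(\tfrac{m-k}2\bigr)\Bigr)+O(d^m)=\eta_k(X)+O(d^m).$$

The varieties $Y$ and $Z$ are cut out by sections of $L^d$ in fixed varieties of dimensions $m$ and $m-1$. Their total Betti numbers are therefore $O(d^m)$. Also $\mu=b_*(\mathbb CX)+O(d^m)$. Now (1-5) follows from Corollary 3.2.2. ∎

### 4.4. Proof of Corollary 1.3.2

Take $k=1$. Write $b_0=b_0(\mathbb RX)$, $b=b_*(\mathbb RX)$, $B=b_*(\mathbb CX)$ and $S=\sum_{i\le(m-3)/2}h^{i,m-i}(X)$. Then $\eta_1=B-2S+O(1)$.

The weight $(-1)^q(1-2q/m)$ equals $1$ for $q=0$ and for $q=m$. For all other $q$ it is at least $-(m-2)/m$. Since $b_m(\mathbb RX)=b_0$, we get from (1-5)

$$2b_0-\frac{m-2}m(b-2b_0)\le\chi_1(\mathbb RX)\le B-2S+\frac{B-b}m+O(d^m).$$

As $m\ge3$ and $b\le B$, it follows that

$$\frac{4(m-1)}m\,b_0\le\frac{m+1}mB+\frac{m-3}m\,b-2S+O(d^m)\le\frac{2(m-1)}mB-2S+O(d^m).$$

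This is the required inequality. For threefolds in $\mathbb P^4$ we have $B=d^4+O(d^3)$ and $S=\binom{d-1}4$, which gives the constant $\frac12\bigl(1-\frac32\cdot\frac1{24}\bigr)=\frac{15}{32}$. ∎

## §5. Estimates uniform in the degree

### 5.1. Proof of Theorem 1.3.3

Put $\ell=d-1\ge2$ and $\lambda=\lfloor\ell/2\rfloor$. The condition $\bigl|\,2|a|-\nu\,\bigr|\le\delta_k$ confines $|a|$ to a set of at most

$$\delta_k+1\le k(\ell-1)+\ell+1\le(2k+4)\lambda$$

consecutive integers. By Lemma 8.1.1,

$$\Pi_k\le(2k+4)\sqrt{\frac3{2(m+1)}}\;\mu_m .$$

Put $e=1-s$. By Lemma 2.3.1(3), $M(-s)$ is the average of the numbers $\chi_k(M)$ with respect to a binomial distribution of $k$, whose mean is $me/2$. Hence (3-4) gives

$$|M(-s)|\le\sqrt{\frac32}\;\frac{4+me}{\sqrt{m+1}}\;\mu_m .$$

From (3-3) we have $B_{m-1}\le\ell^m+m\le\frac32\ell^m\le\frac12\mu_m$. By Lemma 3.2.1, this implies $P_Y(1)+Q(1)\le\frac32\mu_m$. Evaluating (3-2) at $t=-s$, we obtain

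$$|P_X(-s)|\le|P_Z(-s)|+\mu_m\Bigl(\sqrt{\frac32}\;\frac{4+me}{\sqrt{m+1}}+\frac32\,e\Bigr).\tag{5-1}$$

Here $Z$ is a non-singular hypersurface of degree $d$ and dimension $m-2$, so (5-1) can be iterated. In dimension $1$ the set $Z$ is empty. In dimension $0$ the inequality holds trivially, with $Z$ empty and $\mu_0=d$.

For $0\le 2i\le m$ we have $\mu_{m-2i}\le4^{-i}\mu_m$ and $\sqrt{(m+1)/(m+1-2i)}\le\sqrt{2i+1}\le i+1$. Also $\sum_i4^{-i}(i+1)=\frac{16}9$ and $\sum_i4^{-i}=\frac43$. Therefore

$$|P_X(-s)|\le\mu_m\Bigl(\frac{16}9\sqrt{\frac32}\;\frac{4+me}{\sqrt{m+1}}+2e\Bigr)\le5.1\,\frac{4+me}{\sqrt{m+1}}\;\mu_m ,$$

where the last step uses $\sqrt{m+1}\le m\sqrt2$. Finally, (3-3) gives $B_m\ge\ell^{m+2}/d$, so that $\mu_m\le(d/\ell)^2B_m\le\frac94B_m$. ∎

### 5.2. Proof of Corollary 1.3.4

Write $b_q=b_q(\mathbb RX)$ and $b=b_*(\mathbb RX)$.

(1) For even $m$ we have $4b_0\le b+P_X(-1)$, and it is enough to take $s=1$.

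For odd $m$, take $s=1-1/m$, so that $1-s^m>0.63$. By duality,

$$P_X(-s)=\sum_{q<m/2}(-1)^q(s^q-s^{m-q})\,b_q .$$

In this sum $0\le s^q-s^{m-q}\le1-s^m$, and $\sum_{q<m/2}b_q=b/2$. Hence $P_X(-s)\ge(1-s^m)(2b_0-b/2)$. Theorem 1.3.3 gives $P_X(-s)\le60B_m/\sqrt{m+1}$, and (1) follows.

(2) For $\varphi(x)=\exp(-jx)$ with $j=0,1,2,\dots$, apply Theorem 1.3.3 with $s=\exp(-j/m)$. Then $m(1-s)\le j$, so the assertion holds for these functions. They span a dense subspace of $C[0,1]$. Since $\sum b_q\le B_m$, the assertion extends to all continuous $\varphi$.

(3) Choose a continuous $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $[0,\theta]$ and to $0$ on $[\frac12,1]$. Consider the sums of $\varphi(q/m)b_q$ over even $q$ and over odd $q$. By duality their total is at most $B_m/2$. By (2) their difference is $o(1)B_m$. ∎

## §6. Hypersurfaces with arbitrary singularities

### 6.1. Sublevel and superlevel sets

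Call a real polynomial $g$ of degree $d$ in $n$ variables *generic* if the system $\nabla g=0$ is non-degenerate in the sense of 2.2, with all degrees equal to $d-1$. In this section $O(\cdot)$ depends only on $n$. We may therefore assume $d\ge8$.

**6.1.1. Proposition.** *Let $g$ be generic, and let $\alpha,\beta\in\mathbb R$ be different from its complex critical values. Then*

$$b_0(\{g\le\alpha\})+b_0(\{g\ge\beta\})\le\Bigl(\frac14+\frac8{\sqrt n}\Bigr)d^n+O(d^{n-1}).$$

*Proof.* Since $|\nabla g|\to\infty$ at infinity, Morse theory applies to $g$ on $\mathbb R^n$. Put $S_\alpha=\{g\le\alpha\}$.

*Step 1: $b_*(S_{-R})=O(d^{n-1})$ for large $R$.* Let $g_t(x)=t^dg(x/t)$, so that $g_0$ is the leading form of $g$. Then $S_{-R}$ is homothetic to $\{g_t\le-1\}$ for $t=R^{-1/d}$.

For small $t\ge0$, on the set $|g_t+1|\le\frac12$, the quantity $|\nabla g_t|$ is bounded below, and $|\partial_tg_t|$ is bounded above, by positive multiples of $(1+|x|)^{d-1}$. So the field $-\partial_tg_t\,\nabla g_t/|\nabla g_t|^2$ is bounded there. After a cut-off, its flow identifies $\{g_t\le-1\}$ with $\{g_0\le-1\}$.

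The latter set is homotopy equivalent to the region $\{g_0\le0\}$ of the unit sphere. The boundary of this region doubly covers a non-singular hypersurface of degree $d$ in $\mathbb RP^{n-1}$. By the Mayer–Vietoris sequence and (1-1), we get $b_*(S_{-R})\le2B_{n-2}+2$.

*Step 2: a weighted alternating sum.* Put $\varphi(q)=1-q/n$ and $p_q=b_q(S_\alpha)$. Let $H$ now denote the full Hessian of $g$. At a real critical point of index $q$ we have $\operatorname{sign}J=(-1)^q$ and $\varphi(q)=\frac12\bigl(1+\sigma(H)/n\bigr)$.

Consequently, the sum of $(-1)^q\varphi(q)$ over the critical points in $S_\alpha$ is the arithmetic mean of the four numbers

$$\frac1r\sum_{x\in\mathbb R\Sigma}\operatorname{sign}J(x)\,\sigma(G(x)),\qquad G=1,\quad\alpha-g,\quad H,\quad(\alpha-g)H,$$

where $r$ is the size of $G$. By Proposition 2.2.1, each of these is at most $\Pi(2d-2)$ in absolute value. For $d\ge8$ we have $2d-1\le5\lfloor(d-1)/2\rfloor$, so Lemma 8.1.1 gives $\Pi(2d-2)\le6.2\,d^n/\sqrt n$.

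The Morse numbers of $g$ on $S_\alpha$ exceed the Betti numbers of the pair $(S_\alpha,S_{-R})$ by at most $d^n/2$ pairs of adjacent indices. Each such pair changes the weighted sum by $\pm1/n$. Together with Step 1, this gives

$$\sum_q(-1)^q\varphi(q)p_q\le\Bigl(\frac{6.2}{\sqrt n}+\frac1{2n}\Bigr)d^n+O(d^{n-1}).\tag{6-1}$$

*Step 3: a weighted total sum.* Let $c_q$ be the number of all real critical points of $g$ having index $q$. Apply the Morse inequalities below and above the level $\alpha$. Since $\mathbb R^n$ is contractible, they give $c_q\ge p_q+p_{q-1}-O(d^{n-1})$. We have $p_n=0$ and $\sum p_q\le d^n+O(d^{n-1})$. Hence

$$2\sum_q\varphi(q)p_q\le\sum_q\varphi(q)c_q+\frac{d^n}n+O(d^{n-1}).\tag{6-2}$$

*Step 4: conclusion.* Since $\varphi\ge0$ and $\varphi(0)=1$, we have $2p_0\le\sum\varphi(q)p_q+\sum(-1)^q\varphi(q)p_q$. By (6-1) and (6-2),

$$4\,b_0(\{g\le\alpha\})\le\sum_q\varphi(q)c_q+\Bigl(\frac{12.4}{\sqrt n}+\frac2n\Bigr)d^n+O(d^{n-1}).$$

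The same inequality for $-g$ bounds $4\,b_0(\{g\ge\beta\})$, with $\varphi(n-q)=1-\varphi(q)$ in place of $\varphi(q)$. Add the two inequalities and use $\sum c_q\le d^n$. ∎

### 6.2. Proof of Theorem 1.3.5

Every unbounded component of $\{f=0\}$ or of $\{f\ne0\}$ meets all sufficiently large spheres centered at the origin. Under stereographic projection, the sign of $f$ on such a sphere becomes the sign of a polynomial of degree at most $2d$ in $n-1$ variables. Its zero set and the complement of its zero set have $O(d^{n-1})$ components, by [M] and [W] respectively. It remains to count the bounded components.

*The set $\{f\ne0\}$.* Choose a point in each bounded component, and choose $\varepsilon>0$ with $|f|>3\varepsilon$ at these points. Take a generic $g$ of degree $d$ such that $|g-f|<\varepsilon$ on the closures of the bounded components, and such that $\pm\varepsilon$ are not critical values.

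The set $\{|g|\ge\varepsilon\}$ contains the chosen points and misses the boundaries of the bounded components. So the number of these components is at most $b_0(\{g\le-\varepsilon\})+b_0(\{g\ge\varepsilon\})$.

*The set $\{f=0\}$.* Choose disjoint compact neighborhoods of the bounded components, and $\varepsilon>0$, such that $|f|>3\varepsilon$ on the boundaries of these neighborhoods. Take a generic $g$ with $|g-f|<\varepsilon$ on the neighborhoods, again with $\pm\varepsilon$ not critical.

The set $\{|g|\le\varepsilon\}$ has a component inside each neighborhood. The Mayer–Vietoris sequence of $\mathbb R^n=\{g\le\varepsilon\}\cup\{g\ge-\varepsilon\}$ gives

$$b_0(\{|g|\le\varepsilon\})\le b_0(\{g\le\varepsilon\})+b_0(\{g\ge-\varepsilon\}).$$

In both cases Proposition 6.1.1 completes the proof. ∎

## §7. Some examples and applications

### 7.1. Low odd dimensions

For $m=3$ and $k=1$, the inequality (1-5) reads

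$$|6b_0(\mathbb RX)-2b_1(\mathbb RX)|\le6h^{2,1}(X)+b_*(\mathbb CX)-b_*(\mathbb RX)+O(d^3).$$

It yields $2b_0(\mathbb RX)\le b_*(\mathbb CX)-\frac32p_g(X)+O(d^3)$. This is a threefold counterpart of the bound $2b_0(\mathbb RX)\le b_*(\mathbb CX)-p_g(X)$ for surfaces, which follows from (1-1) and (1-2).

By (3-5), Corollary 1.3.2 gives $b_0(\mathbb RX)\le\gamma_m\,v\,d^{m+1}+O(d^m)$ in every ambient variety, with the following constants.

| $m$ | $3$ | $5$ | $7$ | $m\to\infty$ |
|---|---|---|---|---|
| from (1-3) | $1/2$ | $1/2$ | $1/2$ | $1/2$ |
| $\gamma_m$ | $15/32$ | $259/576$ | $30019/69120$ | $1/4$ |

In particular, the real part of a maximal hypersurface of large degree and odd dimension $m\ge3$ cannot consist of spheres, as it does for $m=1$. Here maximal means that (1-1) is an equality.

### 7.2. High dimensions

Let $m$ be odd, let $d\ge3$, and suppose that $\mathbb RX\subset\mathbb RP^{m+1}$ consists of $\mathbb Z/2$-homology spheres. Then $P_X(-s)=(1-s^m)\,b_0(\mathbb RX)$. Theorem 1.3.3 with $s=1-1/m$ gives

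$$b_0(\mathbb RX)\le\frac{96}{\sqrt{m+1}}\;b_*(\mathbb CX).$$

The results go beyond (1-2) in even dimensions too. The Euler characteristic allows a large $b_0$ to be compensated by odd homology in any degree, for instance near the middle one. By Corollary 1.3.4(2), the compensation must take place in low degrees: for every fixed $\theta>0$,

$$b_0(\mathbb RX)\le\sum_{q\ \mathrm{odd},\ q\le\theta m}b_q(\mathbb RX)+o(1)\,b_*(\mathbb CX).$$

*Remarks.*

1. For $m\le2$ the chain (1-5) has no intermediate members, so nothing new is obtained for curves and surfaces.
2. We do not know whether (1-5) is asymptotically sharp for any $0<k<m$, or whether its error term can be removed.
3. The constants $12$, $48$ and $8$ in 1.3.3–1.3.5 have not been optimized, and these three statements are informative only in high dimensions. In low dimensions one should use Theorems 1.3.1 and 3.3.1.

## §8. Appendix: Sums of uniformly distributed integers

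### 8.1. An anti-concentration estimate

**8.1.1. Lemma.** *Let $\ell\ge2$ and $\lambda=\lfloor\ell/2\rfloor$. Let $S$ be a sum of independent integer-valued random variables, $m$ of which are uniform on $\{0,\dots,\ell-1\}$. Then $S$ belongs to any given set of $\lambda$ consecutive integers with probability at most $\sqrt{3/(2(m+1))}$.*

*Proof.* Each of the $m$ uniform variables is less than $2\lambda$ with probability $p=2\lambda/\ell\ge\frac23$. Let $N$ be the number of variables for which this happens. Each of these $N$ variables is the sum of its residue mod $\lambda$ and of $\lambda$ times an independent fair bit.

Condition on everything except these bits. Then $S$ is a constant plus $\lambda$ times a sum of $N$ fair bits. At most one of its values lies in the given set. So the conditional probability is at most

$$2^{-N}\binom N{\lfloor N/2\rfloor}\le\frac1{\sqrt{N+1}} .$$

Since $N$ is binomial with parameters $m$ and $p$,

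$$\mathbb E\,\frac1{\sqrt{N+1}}\le\Bigl(\mathbb E\,\frac1{N+1}\Bigr)^{1/2}\le\frac1{\sqrt{(m+1)p}} .\qquad∎$$
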